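\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\nul}{null}
\DeclareMathOperator{\cyc}{cyc}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\rank}{rank}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\ind}[1]{\mathbf{1}_{\{#1\}}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[The Birthday Law for Random Boolean Tensors]{The Birthday Law for Random Boolean Tensor Powers of Every Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $x^{(1)},\dots,x^{(m)}$ be independent uniform points of $\{\pm1\}^n$ and put $D(n,d)=\sum_{j=0}^d\binom{n-1}{j}$. We prove that, uniformly over all degrees $d\ge2$ and all $m\le D(n,d)$, the tensors $(x^{(i)})^{\otimes d}$ are linearly dependent with probability
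\[
\bigl(1+O(n^{-3})\bigr)\Bigl(1-\prod_{i=1}^{m-1}\bigl(1-i2^{1-n}\bigr)\Bigr).
\]
The second factor is the probability that two samples agree up to sign. The analogous formula holds for every fixed rank defect. This replaces Luh's bound $n^{-1/2+o(1)}$ for fixed $d$ by an asymptotic formula with no restriction on the growth of $d$. In particular, the rate $2^{-n+o(n)}$ that he conjectured at $m=D(n,d)$ holds exactly when $d=o(n)$.
\end{abstract}

\maketitle

\section{Introduction}

Two sign vectors that agree up to sign have proportional tensor powers, so a sample containing such a pair is linearly dependent. We show that these coincidences account for almost all of the probability of dependence. This holds for every order $d\ge2$, however it varies with $n$, and for every sample size that the dimension permits.

The tensors $x^{\otimes d}$ with $x\in\{\pm1\}^n$ span a real vector space of dimension
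\[
D=D(n,d)=\sum_{j=0}^d\binom{n-1}{j}.
\]
Draw $x^{(1)},\dots,x^{(m)}$ independently and uniformly from $\{\pm1\}^n$, and define
\[
\delta_{n,d}(m)=m-\dim\operatorname{span}\{(x^{(i)})^{\otimes d}:i\le m\},\qquad
p_{n,d}(m)=\P(\delta_{n,d}(m)\ge1).
\]
Answering a question of Baldi and Vershynin \cite{BV}, Luh \cite[Theorem 1.1]{Luh} proved that $p_{n,d}(D)\le(\log n)^{O_d(1)}/\sqrt n$ for fixed $d$. He conjectured that the true value is $2^{-n+o(n)}$, and asked what happens when $d$ grows.

Let $R_m$ be the number of indices $i\le m$ such that $x^{(i)}=\pm x^{(j)}$ for some $j<i$. Then $\delta_{n,d}(m)\ge R_m$, and our main theorem says that this inequality is sharp at the level of probabilities.

\begin{theorem}[The birthday law]\label{thm:main}
Fix $k\ge1$. Uniformly over $n\ge2$, $d\ge2$ and $k<m\le D(n,d)$,
\[
\P(\delta_{n,d}(m)\ge k)=\Bigl(1+O_k\Bigl(\frac{n}{D(n,d)^2}+2^{-n/2}\Bigr)\Bigr)\P(R_m\ge k).
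\]
In particular, with an absolute implied constant,
\[
p_{n,d}(m)=\bigl(1+O(n^{-3})\bigr)\Bigl(1-\prod_{i=1}^{m-1}\bigl(1-i2^{1-n}\bigr)\Bigr).
\]
\end{theorem}

The hypothesis $d\ge2$ cannot be removed. The case $d=1$, $m=n$ is the singularity problem for sign matrices, whose exponential rate was found by Tikhomirov \cite{Tik}. Hu, Song and Wu \cite{HSW} recently proved that $p_{n,1}(n)=(2+o(1))n^22^{-n}$. This is twice the birthday probability, because coordinates can coincide as well as samples. For $d=1$ and $m<n$, see Xie \cite{Xie}.

For $d\ge2$ and $m=D$, the best earlier bound that we know is $O_d(\log n/\sqrt n)$ for fixed $d$. As anticipated in \cite{Luh}, it follows from the argument there and the optimal polynomial Littlewood--Offord inequality, a proof of which is presented in \cite{Gre}. Growing degrees have been studied below the dimension threshold in connection with Reed--Muller codes, starting with Abbe, Shpilka and Wigderson \cite{ASW}. Bhandari, Harsha, Saptharishi and Srinivasan \cite{BHSS} proved independence with high probability for $m=(1-\varepsilon)D$ when $d/n$ is below a small constant.

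The next two subsections describe the proof.

\subsection{Distinct samples and a near-square moment estimate}
Theorem \ref{thm:main} follows from an estimate for sampling without coincidences.

\begin{theorem}[Distinct samples]\label{thm:distinct}
For every $k\ge1$ there is a constant $C_k$ such that, whenever $2\le d\le(n-1)/9$ and $m\le D(n,d)$,
\[
\P(\delta_{n,d}(m)\ge k\mid R_m=0)\le C_k(n2^{-n})^k.
\]
If $m\le D(n,d)-2n$, the bound improves to $C_k2^{-(k+1/2)n}$.
\end{theorem}

The constant $1/9$ suffices because, at that degree, $D$ is already exponentially larger than the birthday scale $2^{n/2}$.

We take three ideas from \cite{Luh}: translating to polynomial evaluations, counting binary relations through biases, and treating the last samples separately. The binary estimate that we need is considerably stronger than the one there. For $D-O(n)$ distinct samples, Proposition \ref{prop:nearsquare} controls a truncated exponential moment of the nullity over $\F_2$, with base $2^{n-1}$ and uniformly in $d$. Its main input is that, with probability $1-2^{-\Omega(n^2)}$, every nonzero binary polynomial vanishing on the sample has exponentially small bias.

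\subsection{From the binary kernel to the last sample}
A bound for the last sample cannot come from $\F_2$ alone, since a binary hyperplane typically contains half of the cube. We therefore follow a primitive integer normal vector modulo $2,4,8,\dots$ and show that each new digit roughly halves its zero set, until only $O(n)$ unexposed points remain.

If $s$ dimensions are left, the moment estimate shows that a proportion about $2^{-s}$ of residue vectors misbehave at a given digit. A digit that does not shrink the zero set at all makes the vector $2^s$ times more likely to be a normal vector, so the union bound just fails. The missing exponential factor comes from additive combinatorics modulo $4$. Too many bad vectors would produce a large set $A$ with $A+A+A$ small, whereas $\{g+2g':g,g'\in A\}$ must be large.

Counting bad normal vectors by choosing them at random is the principle behind inversion of randomness \cite{Tik}, and it is combined with high moments in \cite{HSW}. Counting them modulo a prime is the approach of \cite{FJLS}. Kernel vectors are also followed through the powers of a prime in the recent work \cite{Reg} on regular graphs. Our lifting statement, Proposition \ref{prop:lift}, requires no independence between the coordinates of a sample.

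\subsection{Consequences}
Theorem \ref{thm:main} determines the degrees for which $D$ independent samples form a basis with high probability. The transition occurs at $d/n=0.1100\ldots$, and at the birthday scale the rank defect has a Poisson limit. The case $d=2$ also makes the failure probabilities in the geometric applications of \cite{Luh} exponentially small.

\subsection{Further work}
Two questions about Theorem \ref{thm:distinct} are not settled here. We expect its failure probability to be far below $2^{-n}$, and to be governed by dependencies among $2^{d+1}$ points. Our method cannot show this, since the last step uses a single sample for each unit of defect. We also do not prove Theorem \ref{thm:distinct} for $d>(n-1)/9$, a range that Theorem \ref{thm:main} does not require.

\subsection{Organization}
Section \ref{sec:dim} collects dimension estimates, and Section \ref{sec:reduction} reduces Theorem \ref{thm:main} to Theorem \ref{thm:distinct}. Sections \ref{sec:boolean}, \ref{sec:kernel} and \ref{sec:nearsquare} contain the binary part of the argument. Section \ref{sec:lift} proves the lifting statement and Section \ref{sec:last} completes the proof. The consequences are in Section \ref{sec:applications}.

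\section{Dimension estimates}\label{sec:dim}

We write $\log$ for the logarithm to base $2$ and $H$ for the binary entropy function. Put
\[
r=n-1,\qquad N=2^r,\qquad K(a,e)=\sum_{0\le j\le e}\binom aj,
\]
so that $D=K(r,d)$. Constants are absolute unless stated otherwise. By enlarging the constants in the theorems, we may and do assume that $r$ is large in terms of $k$.

Since $\binom{a-1}{j-1}=\frac ja\binom aj$, for $e\ge0$ we have
\begin{equation}\label{eq:pascal}
K(a,e)-K(a-1,e)=K(a-1,e-1)\le\frac eaK(a,e).
\end{equation}

\begin{lemma}\label{lem:dim}
Let $2\le d\le r/9$, $t_0=\lfloor4r/5\rfloor$ and $K_t=K(r-t,d)$. Then
\[
r^2/2\le D\le N^{0.51},\qquad 4^{d-3}r^2/d^2\le2^{-d}D\le N^{0.393},
\]
and $K_t\ge\max\{2^{-2t/5}D,\ r^2/60\}$ for $0\le t\le t_0$.
\end{lemma}

\begin{proof}
The displayed bounds follow from $D\ge K(r,2)$ and $(r/d)^d\le D\le N^{H(d/r)}$. Here $H(1/9)=0.5032\ldots$, and $H(\alpha)-\alpha$ increases on $[0,1/9]$. Also $K_t\ge\binom{r-t_0}{2}\ge r^2/60$.

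Let $d_0=\lfloor r/9\rfloor$. By \eqref{eq:pascal}, $K_t/D\ge\prod_{0\le i<t}(1-d_0/(r-i))$. The factors decrease, so it suffices to bound their geometric mean at $t=t_0$. There the product equals
\[
\binom{r-t_0}{d_0}\Big/\binom r{d_0}=N^{H(5/9)/5-H(1/9)+o(1)}\ge N^{-0.31}\ge2^{-2t_0/5}.\qedhere
\]
\end{proof}

\section{Reduction to monomial evaluations at distinct points}\label{sec:reduction}

Let $Q=\{0,1\}^r$, which we also regard as $\F_2^r$. For $z\in Q$ define
\[
\Phi(z)=\Bigl(\prod_{i\in I}z_i\Bigr)_{I\subset[r],\ |I|\le d}\in\Z^D.
\]
We recall the reduction of \cite{Luh}. Associate to $x\in\{\pm1\}^n$ the point $z\in Q$ given by $x_ix_n=1-2z_i$. This identifies the pairs $\{x,-x\}$ with the points of $Q$. Apart from repetitions, the coordinates of $x_n^dx^{\otimes d}$ are exactly the products $\prod_{i\in I}(1-2z_i)$ with $|I|\le d$. These are obtained from $\Phi(z)$ by a fixed invertible triangular map.

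Thus the tensors have the same real rank as the corresponding vectors $\Phi(z)$. In particular, $\delta_{n,d}(m)$ is nonincreasing in $d$ for a given sample. Conditioned on $R_m=i$, the sampled points form a uniform $(m-i)$-subset of $Q$.

\begin{proof}[Proof of Theorem \ref{thm:main}, assuming Theorem \ref{thm:distinct}]
Put $\lambda=\min\{1,m^2/N\}$. A union bound gives $\P(R_m=i)\le\lambda^i$. We also have $\P(R_m\ge k)=\Omega_k(\lambda^k)$. Indeed, by monotonicity we may assume that $m\le\sqrt N$. There are $\Omega_k(m^{2k})$ partitions of $[m]$ into $m-k$ blocks, and each is the pattern of coincidences with probability at least $N^{-k}/2$.

Suppose that $d\le r/9$. Let $\eta_j=N^{-j-1/2}$ if $m\le D-2n$, and $\eta_j=(r/N)^j$ otherwise. Conditioning on $R_m=k-j$ and applying Theorem \ref{thm:distinct}, we get
\[
0\le\frac{\P(\delta_{n,d}(m)\ge k)}{\P(R_m\ge k)}-1\le O_k(1)\sum_{j=1}^k\eta_j\lambda^{-j}.
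\]
In the first case $N\lambda\ge1$, so the right side is $O_k(N^{-1/2})$. In the second case $m\ge D/2$, so it is $O_k(r/D^2+r/N)$.

Now suppose that $d>r/9$, and let $D_0=K(r,\lfloor r/9\rfloor)\ge N^{0.502}$. If $m\le D_0$, monotonicity in $d$ and the previous case give relative error $O_k(N^{-1/2})$. If $m>D_0$, take $k$ disjoint groups of $\lfloor D_0/k\rfloor$ samples. Each contains a coincidence except with probability $\exp(-N^{0.003})$. Both probabilities in the theorem are then $1-O_k(N^{-1/2})$.
\end{proof}

\emph{In Sections \ref{sec:boolean}--\ref{sec:last} we assume that $2\le d\le r/9$.}

\section{Low-degree polynomials over $\F_2$}\label{sec:boolean}

Let $\cQ_{a,e}$ be the space of functions $\F_2^a\to\F_2$ of degree at most $e$, with $\cQ_{a,e}=\{0\}$ for $e<0$. The \emph{weight} and \emph{bias} of $g$ are
\[
\wt(g)=\P_z(g(z)=1),\qquad\beta(g)=\E_z(-1)^{g(z)}=1-2\wt(g).
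\]
The derivative $\partial_xg(z)=g(z)+g(z+x)$ of $g\in\cQ_{a,e}$ lies in $\cQ_{a,e-1}$.

A set $T\subset Q$ is a \emph{relation} if $\sum_{z\in T}\Phi(z)\equiv0\pmod2$. The relations contained in $S\subset Q$ form a vector space under symmetric difference. We denote its dimension by $\nul S$ and the union of its members by $\cyc S$. The \emph{binary rank} of $S$ is $|S|-\nul S$. Its \emph{binary kernel} is
\[
\cW(S)=\{g\in\cQ_{r,d}:g|_S=0\},\qquad\dim\cW(S)=D-|S|+\nul S.
\]
We use the following known facts, which hold in every degree.
\begin{itemize}
\item[(F1)] A nonzero $g\in\cQ_{r,d}$ has weight at least $2^{-d}$, and a nonempty relation has at least $2^{d+1}$ points. A member of $\cQ_{r,d}$ is determined by its values on any Hamming ball of radius $d$. See \cite[Chapter 13]{MS}.
\item[(F2)] A set of at least $2^a$ points has binary rank at least $K(a,d)$. See \cite{Wei,BHL}.
\end{itemize}

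\subsection{Small bias and small weight}
The first lemma is the entropy bound of Rao and Sprumont \cite{RS}, with an arbitrary center.

\begin{lemma}\label{lem:list}
For any $y:\F_2^a\to\F_2$ and $0\le w\le1/2$, at most $2^{H(w)K(a,e)}$ polynomials $g\in\cQ_{a,e}$ satisfy $\wt(g+y)\le w$.
\end{lemma}

\begin{proof}
Choose $g$ uniformly among these polynomials. By (F1), its entropy is at most the sum of $H(\P(g(z)\ne y(z)))$ over any ball of radius $e$. Average over the center of the ball and use the concavity of $H$.
\end{proof}

The next estimate is a variant of the bias tail bounds in \cite{BHL,SS}.

\begin{lemma}\label{lem:tail}
Let $b_t=2^{2-t/2}$, where $0\le t\le t_0$. For uniform $g\in\cQ_{r,d}$,
\[
\P(|\beta(g)|\ge b_t)\le3\cdot2^{-K_t/6}.
\]
\end{lemma}

\begin{proof}
Call a $t$-dimensional subspace $V$ \emph{favorable} for $g$ if $(-1)^g$ has positive mean on at least $3/4$ of the cosets of $V$. Fix $g$ with $\beta(g)\ge b_t$, and choose $V$ and $z$ uniformly. The mean of $(-1)^g$ on $z+V$ has expectation $\beta(g)$. Its variance is at most $2^{-t}$ by Parseval's identity, since a nonzero frequency lies in $V^\perp$ with probability at most $2^{-t}$. Hence this mean is nonpositive with probability at most $1/16$. By Markov's inequality, $V$ is favorable with probability at least $3/4$.

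Now fix $V$ and any $g$, and add to $g$ a uniform polynomial $g'$ of degree at most $d$ on $Q/V$. If $V$ is favorable for $g+g'$, then $g'$ equals the majority value of $g$ on at least $3/4$ of the cosets. By Lemma \ref{lem:list} and $H(1/4)<5/6$, this has probability at most $2^{-K_t/6}$. Comparing the two estimates gives $\P(\beta(g)\ge b_t)\le\frac43\,2^{-K_t/6}$. Negative bias is symmetric.
\end{proof}

By Lemma \ref{lem:dim}, we can fix an absolute constant $t_1\ge5$ such that
\begin{equation}\label{eq:t1}
b_{t-1}D\le K_t/100\qquad(t_1\le t\le t_0).
\end{equation}
Note also that $b_{t_0}\le6N^{-2/5}$ and $K_{t_1}=\Omega(D)$.

For small weights we use the derivative method of Kaufman, Lovett and Porat \cite{KLP}, in the iterated form of \cite{ASW,SS}.

\begin{lemma}\label{lem:low}
For $\ell\ge1$, the number $M_\ell$ of $g\in\cQ_{r,d}$ with $\wt(g)\le2^{-\ell-2}$ satisfies
\[
\log M_\ell=O(d^3r+\ell\,9^{-\ell}D).
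\]
\end{lemma}

\begin{proof}
By (F1), $M_\ell=1$ for $\ell\ge d-1$. Let $\ell\le d-2$, let $g$ be counted by $M_\ell$, and choose $x_1,\dots,x_\ell$ uniformly. For fixed $z$, the value $\partial_{x_1}\cdots\partial_{x_\ell}g(z)$ is $g(z)$ plus the values of $g$ at $2^\ell-1$ uniformly distributed points. It therefore equals $g(z)$ with probability at least $3/4$. By Hoeffding's inequality, some majority of $O(\ell)$ such derivatives differs from $g$ on at most a $2^{-\ell-4}$ fraction of $Q$.

A derivative is zero if its directions are dependent. Otherwise it is a polynomial of degree at most $d-\ell$ on the quotient by their span. By \eqref{eq:pascal}, there are at most $N^\ell2^{9^{-\ell}D}$ possibilities for it. Two polynomials with the same approximating majority have a sum counted by $M_{\ell+1}$. Hence
\[
\log M_\ell\le\log M_{\ell+1}+O(\ell^2r+\ell\,9^{-\ell}D),
\]
and the lemma follows by iteration.
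\end{proof}

\subsection{Intermediate weights}
For weights bounded away from $0$ and $1/2$, the constant in the exponent matters. We use a counting version of Ar\i kan's recursion for the Bhattacharyya parameter \cite{Ari}.

\begin{lemma}\label{lem:middle}
There is a continuous function $\psi:(0,1)\to(0,\infty)$ such that, for each fixed $0<w<1/2$ and uniformly in $2\le d\le r/9$,
\[
\log|\{g\in\cQ_{r,d}:\wt(g)\le w\}|\le\Bigl(\log\frac1{1-w}-\psi(1-2w)+o(1)\Bigr)D.
\]
\end{lemma}

\begin{proof}
Let $M(a,e)\le2^{K(a,e)}$ be a counting function. Define its \emph{exponent} as the infimum of those $\lambda\ge0$ such that, for each fixed $i$,
\[
M(a,e)\le2^{\lambda K(a,e)+O(a)}\qquad(a\ge1,\ e\le a/9+i).
\]
The implied constant may depend on $M$, $\lambda$ and $i$. Suppose that
\begin{equation}\label{eq:rec}
M(a,e)\le2^aM'(a-1,e-1)M''(a-1,e),
\end{equation}
where $M'$ and $M''$ have exponents at most $\lambda'$ and $\lambda''$, with $\lambda'\ge\lambda''$. Then \eqref{eq:pascal} shows that $M$ has exponent at most $\frac19\lambda'+\frac89\lambda''$.

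\smallskip\noindent\emph{Step I: A weighted recursion.}
For $L:\F_2^a\to\R$ and $g\in\cQ_{a,e}$, put $\phi(z)=\exp(-L(z)(-1)^{g(z)})$ and $E_L(g)=\E_z\phi(z)$. Let $\Lambda(\zeta)$ be the exponent of
\[
P_\zeta(a,e)=\max_L|\{g\in\cQ_{a,e}:E_L(g)\le\zeta\}|.
\]
The function $\Lambda$ is nondecreasing and at most $1$. Since $\phi\ge1$ wherever $(-1)^g\ne\sgn L$, Lemma \ref{lem:list} gives $\Lambda(\zeta)\le H(\zeta)$ for $\zeta\le1/2$.

Suppose that $E_L(g)\le\zeta$. The average of $\E_z\phi(z)\phi(z+x)$ over all $x$ is $E_L(g)^2$, and the term $x=0$ is at least this large. So some $x\ne0$ has $\E_z\phi(z)\phi(z+x)\le\zeta^2$. Fix a linear hyperplane $V_x$ not containing $x$. Then $g$ is determined by $x$, $g^-=\partial_xg|_{V_x}$ and $g^+=g|_{V_x}$. On $V_x$ define
\begin{align*}
L^-(z)&=\sgn(L(z)L(z+x))\min\{|L(z)|,|L(z+x)|\},\\
L^+(z)&=L(z)+(-1)^{g^-(z)}L(z+x).
\end{align*}
The integrand of $E_{L^-}(g^-)$ is at most $\max\{\phi(z),\phi(z+x)\}$, and that of $E_{L^+}(g^+)$ equals $\phi(z)\phi(z+x)$. Hence $E_{L^-}(g^-)\le2\zeta$ and $E_{L^+}(g^+)\le\zeta^2$. Choosing $x,g^-,g^+$ in this order proves \eqref{eq:rec} for the triple $(P_\zeta,P_{2\zeta},P_{\zeta^2})$. Therefore
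\begin{equation}\label{eq:Lambda}
\Lambda(\zeta)\le\tfrac19\Lambda(2\zeta)+\tfrac89\Lambda(\zeta^2)\qquad(0<\zeta<1).
\end{equation}

\smallskip\noindent\emph{Step II: Solving the recursion.}
Write $u_+=\max\{u,0\}$. We claim that $\Lambda\le f$, where $f(\zeta)=1-(1-\zeta)_+^{3/10}$. First, $f$ satisfies the reverse of \eqref{eq:Lambda}, which amounts to
\[
\frac19\Bigl(\frac{(1-2\zeta)_+}{1-\zeta}\Bigr)^{3/10}+\frac89(1+\zeta)^{3/10}\ge1.
\]
For $\zeta\ge1/2$ this holds because $(3/2)^{3/10}=1.129\ldots>9/8$. On $[0,1/2]$ the left side is concave, and the inequality holds at both endpoints.

Suppose that $\mu=\sup_{\zeta>0}(\Lambda-f)(\zeta)>0$, and put $\xi=\mu-\Lambda+f\ge0$. Then $\xi(\zeta)\ge\frac89\xi(\zeta^2)$ on $(0,1)$. The two upper bounds on $\Lambda$ noted in Step I give $\eta>0$ such that $\xi\ge\mu/2$ outside $[\eta,1-\eta]$. A bounded number of squarings moves this interval below $\eta$. Thus $\inf\xi>0$, contrary to the definition of $\mu$.

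\smallskip\noindent\emph{Step III: Hamming weight.}
Let $\Lambda_0(w)$ be the exponent of the number of polynomials of weight at most $w$. Write $b=1-2w$ and $G(b)=\log(1+b)$, so that $\log\frac1{1-w}=1-G(b)$. Define
\[
\psi(b)=\tfrac89b^{3/5}+\tfrac19G((2b-1)_+)-G(b).
\]
The ratio $G(b)/b^{3/5}$ increases on $(0,1]$, since $(1+b)\ln(1+b)\le2b\ln2<5b/3$. In particular $G(b)\le b^{3/5}$. As $G(1/2)<0.585<0.586<\frac89\,2^{-3/5}$, we also get $\psi>0$ on $(0,1/2]$. On $[1/2,1]$, the second derivative of $\psi$ with respect to $\ln b$ is
\[
\frac8{25}b^{3/5}-\frac b{(1+b)^2\ln2}\le\frac8{25}-\frac2{9\ln2}<0.
\]
Since $\psi(1)=0$, it follows that $\psi>0$ on $(0,1)$.

If $\wt(g)\le w$, the constant function $L=\frac12\ln\frac{1-w}w$ gives $E_L(g)\le\sqrt{1-b^2}$. Decompose $g$ as in Step I. Then $\wt(g^-)\le2w$ and $E_{L^+}(g^+)\le1-b^2$. Suppose we know that $\Lambda_0(2w)\le1-G((2b-1)_+)$, as is trivial for $w\ge1/4$. This bound is at least $f(1-b^2)=1-b^{3/5}$, so \eqref{eq:rec} yields
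\[
\Lambda_0(w)\le\tfrac19\bigl(1-G((2b-1)_+)\bigr)+\tfrac89(1-b^{3/5})=1-G(b)-\psi(b).
\]
This supplies the required hypothesis for $w/2$, so the bound holds for all $w\in(0,1/2)$ by induction. Finally, the error $O(r)$ is $o(D)$ because $d\ge2$.
\end{proof}

\section{Structure of the binary kernel}\label{sec:kernel}

The preceding counts show that a nearly square sample excludes all biased polynomials at once.

\begin{proposition}\label{prop:kernel}
There is $c_1\in(0,1/10)$ with the following property. Let $S$ be a uniform set of a given size containing a fixed set $T\subset Q$, where $|S\setminus T|\ge D-c_1r^2$. With probability at least $1-2^{-c_1r^2}$, every nonzero $g\in\cW(S)$ has $|\beta(g)|\le N^{-1/3}$.
\end{proposition}

\begin{proof}
Put $\pi(g)=\max\{1/2,1-\wt(g)\}$. A fixed $g$ vanishes on $S$ with probability at most $\pi(g)^{|S\setminus T|}\le2^{c_1r^2}\pi(g)^D$. It therefore suffices to prove that
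\[
\sum_{g\ne0,\ |\beta(g)|>N^{-1/3}}\pi(g)^D\le2^{-\Omega(r^2)}
\]
and then take $c_1$ small.

\smallskip\noindent\emph{Case I: $|\beta(g)|<b_{t_1}$.}
Here $b_t\le|\beta(g)|<b_{t-1}$ for some $t_1<t\le t_0$. By Lemma \ref{lem:tail} and \eqref{eq:t1}, each $t$ contributes at most $3\cdot2^{-K_t/6}e^{b_{t-1}D}\le3\cdot2^{-K_t/7}$. Recall that $K_t\ge r^2/60$.

\smallskip\noindent\emph{Case II: $\beta(g)\le-b_{t_1}$.}
Now $\pi(g)=1/2$, and the contribution is at most $3\cdot2^{-K_{t_1}/6}$.

\smallskip\noindent\emph{Case III: $\wt(g)\le2^{-\ell_0-2}$, for a large absolute constant $\ell_0$.}
By (F1), we have $2^{-\ell-3}<\wt(g)\le2^{-\ell-2}$ for some $\ell_0\le\ell\le d-2$. Lemma \ref{lem:dim} gives $d^3r=o(2^{-d}D)$. By Lemma \ref{lem:low}, each $\ell$ therefore contributes at most
\[
M_\ell\,2^{-2^{-\ell-3}D}\le2^{-2^{-\ell-4}D}\le2^{-r^2/64}.
\]

\smallskip\noindent\emph{Case IV: The remaining polynomials.}
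Their weights lie in a fixed compact subinterval of $(0,1/2)$. Divide it into finitely many sufficiently short intervals, and apply Lemma \ref{lem:middle} at the right endpoint of each. The contribution is $2^{-\Omega(D)}$.
\end{proof}

\section{Near-square moment estimate}\label{sec:nearsquare}

We bound relations of intermediate, small and large size separately, and then combine the bounds.

\subsection{Relations of intermediate size}

\begin{lemma}\label{lem:medium}
There are $\theta,c_2\in(0,1)$ such that a uniform set $S$ of a given size at most $D$ contains a relation with size in $[r/120,\theta D]$ with probability at most $2^{-c_2r^2}$.
\end{lemma}

\begin{proof}
By orthogonality of characters, $\ell$ independent uniform points satisfy $\sum_i\Phi(z_i)\equiv0\pmod2$ with probability $\E_g\beta(g)^\ell$. For $\ell\le D$ they are distinct with probability at least $2^{-\ell}$. By Lemma \ref{lem:tail}, the expected number of relations of size $\ell$ in $S$ is thus at most
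\[
\binom D\ell2^\ell\Bigl(b_{t_0}^\ell+3\sum_{t_1<t\le t_0}b_{t-1}^\ell2^{-K_t/6}+3\cdot2^{-K_{t_1}/6}\Bigr).
\]
By (F1) we need only consider $\ell\ge2^{d+1}$. Lemma \ref{lem:dim} then bounds the first term by $(2eDb_{t_0}/\ell)^\ell\le N^{-\ell/200}$. After summation over $\ell$, the term indexed by $t$ is at most $3e^{2b_{t-1}D}2^{-K_t/6}\le3\cdot2^{-K_t/8}$. The last term sums over $\ell\le\theta D$ to $2^{-\Omega(D)}$ when $\theta$ is small.
\end{proof}

Call a relation \emph{short} if it has fewer than $r/120$ points, and \emph{long} if it has more than $\theta D$. Call $S$ \emph{gapped} if every relation in $S$ is short or long. In a gapped set the short relations form a subspace. Their union $T$ has $|T|<r/60$, because a uniform member of this subspace has expected size $|T|/2$. Consequently the short relations are exactly the relations contained in $T$.

\subsection{Short relations}
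Call $T$ \emph{cyclic} if $T=\cyc T$. A nonempty cyclic set has at least $2^{d+1}\ge8$ points.

\begin{lemma}\label{lem:short}
For $8\le\ell\le r/60$,
\[
\sum_{T\text{ cyclic},\ |T|=\ell}(D/N)^\ell N^{\nul T}\le r^2N^{-(\log\ell)/4}.
\]
\end{lemma}

\begin{proof}
Let $T$ be cyclic of size $\ell$ and binary rank $\rho$. Let $\rho_1$ be the dimension of the space of affine $\F_2$-valued functions restricted to $T$. We first show that $\rho_1\le2\rho/3$.

Build $T$ in stages, starting from the empty set. Given $T'\subsetneq T$, add an inclusion-minimal nonempty set of the form $P=R\setminus T'$, where $R\subset T$ is a relation. By minimality, the binary rank increases by $|P|-1$. The affine rank increases by $\dim U$, where $U\subset\F_2^P$ consists of the restrictions of the affine functions that vanish on $T'$. If $f$ is such a function and $f'$ is any affine function, then $d\ge2$ gives
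\[
\sum_{z\in P}f(z)f'(z)=\sum_{z\in R}f(z)f'(z)=0.
\]
Thus $U\subset U^\perp$ and $\dim U\le|P|/2$. Moreover, the support of a nonzero member of $U$ is a relation for degree one, so $U\ne\{0\}$ forces $|P|\ge4$. In all cases $\dim U\le\frac23(|P|-1)$, and summing over the stages gives $\rho_1\le2\rho/3$.

There are at most $N^{\rho_1}2^{\rho_1\ell}$ sets with given $\rho_1$: choose an affine basis, and then choose the points in its affine hull. Next, $a=\lfloor\log\ell\rfloor>d$, so (F2) gives $\rho\ge da\ge\frac12d\log\ell$. Since $D\le r^d$ and $\ell/\log\ell\le r/(30\log r)$, we obtain $D^\ell\le N^{\rho/15}$. The sets with given $(\rho_1,\rho)$ therefore contribute at most
\[
N^{\rho_1}2^{\rho_1\ell}D^\ell N^{-\rho}\le N^{(2/3+1/60+1/15-1)\rho}=N^{-\rho/4}\le N^{-(\log\ell)/4}.
\]
There are at most $r^2$ such pairs.
\end{proof}

\subsection{Long relations}
Let $u(S)$ be the largest dimension of a space of relations in $S$ whose nonzero members are all long.

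\begin{lemma}\label{lem:long}
Fix $T\subset Q$ with $|T|\le r$. Let $S$ be a uniform $(D-s)$-set containing $T$, where $0\le s\le c_1r^2/4$. For every integer $1\le u\le\theta r/12$,
\[
\P(u(S)\ge u)\le4\cdot2^{-us}+3\cdot2^{-c_1r^2}.
\]
\end{lemma}

\begin{proof}
Let $m'=\lfloor c_1r^2/4\rfloor$. Choose distinct $z_1,\dots,z_{m'}$ uniformly from $S\setminus T$, and remove them from $S$ to form $S'$. Call a binary $u\times m'$ matrix \emph{spread} if every nontrivial combination of its rows has at least $\theta m'/2$ nonzero entries.

Suppose that $u(S)\ge u$, and fix a $u$-dimensional space witnessing this. By Hoeffding's inequality, all its nonzero members contain at least $\theta m'/2$ of the $z_i$ with probability at least $1-2^ue^{-\Omega(m')}\ge1/2$. In that case some spread matrix $(\lambda_{ji})$ satisfies
\begin{equation}\label{eq:spread}
\sum_{i=1}^{m'}\lambda_{ji}\Phi(z_i)\in\operatorname{span}_{\F_2}\Phi(S')\qquad(1\le j\le u).
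\end{equation}

Now condition on $S'$, and assume that it satisfies the conclusion of Proposition \ref{prop:kernel}. At the cost of a factor $2$ we may take the $z_i$ independent and uniform on $Q$, since $m'D/N=o(1)$. For a fixed spread matrix, orthogonality of characters shows that \eqref{eq:spread} has probability
\[
\E_{g_1,\dots,g_u\in\cW(S')}\prod_{i=1}^{m'}\beta\Bigl(\sum_j\lambda_{ji}g_j\Bigr)\le2^{-u(s+m')}+N^{-\theta m'/6}.
\]
To see the inequality, note that $\dim\cW(S')\ge s+m'$. If some $g_j$ is nonzero, evaluation at a point of its support shows that at least $\theta m'/2$ of the sums $\sum_j\lambda_{ji}g_j$ are nonzero.

A union bound over the matrices now gives
\[
\tfrac12\P(u(S)\ge u)\le2^{-c_1r^2}+2\bigl(2^{-us}+N^{-\theta m'/12}\bigr),
\]
which implies the lemma.
\end{proof}

\subsection{The moment bound}
Set
\[
\gamma=\min\{c_1/4,\ c_2/2,\ \theta/12\},\qquad\nul^*S=\min\{\nul S,\lfloor\gamma r\rfloor\}.
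\]

\begin{proposition}\label{prop:nearsquare}
Let $2r\le s\le\gamma r^2$ be an integer, and let $S$ be a uniform set of a given size at most $D-s$. For every $\ell\ge8$,
\[
\E\bigl[N^{\nul^*S}\ind{|\cyc S|\ge\ell}\bigr]\le r^3N^{-(\log\ell)/4}+O(N2^{-s}).
\]
In particular, whenever $|S|\le D-2r$,
\begin{equation}\label{eq:nulltail}
\E N^{\nul^*S}\le2,\qquad\P(\nul S\ge u)\le N^{-u-1/2}\quad(1\le u\le\lfloor\gamma r\rfloor).
\end{equation}
\end{proposition}

\begin{proof}
By monotonicity assume that $|S|=D-s$. By Lemma \ref{lem:medium}, sets that are not gapped contribute at most $N^{\gamma r}2^{-c_2r^2}\le2^{-s}$.

For gapped $S$, let $T$ be the union of the short relations. Then $\nul S=\nul T+u(S)$, and $\cyc S=T$ if $u(S)=0$. For any fixed $T$ with $|T|\le r$, Lemma \ref{lem:long} gives
\[
\E\bigl[N^{\min\{u(S),\lfloor\gamma r\rfloor\}}\ind{u(S)\ge1}\bigm|T\subset S\bigr]
\le\sum_{1\le u\le\gamma r}N^u\bigl(4\cdot2^{-us}+3\cdot2^{-c_1r^2}\bigr),
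\]
which is $O(N2^{-s})$. Also $\P(T\subset S)\le(D/N)^{|T|}$. The gapped sets therefore contribute at most
\[
\sum_{T\text{ cyclic},\ |T|<r/60}(D/N)^{|T|}N^{\nul T}\bigl(\ind{|T|\ge\ell}+O(N2^{-s})\bigr),
\]
where the empty set is included. Lemma \ref{lem:short} proves the first assertion. For $s=2r$ and $\ell=8$ it gives $\E[N^{\nul^*S}\ind{\nul S\ge1}]\le N^{-1/2}$, and \eqref{eq:nulltail} follows.
\end{proof}

Real rank is at least binary rank. Thus \eqref{eq:nulltail} already proves the second assertion of Theorem \ref{thm:distinct}.

\section{Anti-concentration by $2$-adic lifting}\label{sec:lift}

This section concerns arbitrary finitely supported measures on $\Z^s$.

\subsection{Large Fourier coefficients modulo $4$}
We use the following standard combination of the Balog--Szemer\'edi--Gowers theorem and Pl\"unnecke's inequality \cite[Sections 2.5 and 6.5]{TV}. There is an absolute $C_0$ such that, if a finite nonempty subset $A$ of an abelian group contains at least $|A|^3/\kappa$ solutions of $g_1-g_2=g_3-g_4$, then some $A'\subset A$ satisfies
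\begin{equation}\label{eq:bsg}
|A'|\ge(2\kappa)^{-C_0}|A|,\qquad|A'+A'+A'|\le(2\kappa)^{C_0}|A|.
\end{equation}

\begin{lemma}\label{lem:four}
There is $c_3>0$ such that the following holds. Let $\sigma$ be a positive measure on $\Z^s$ of mass at most $2$, and let $L\ge1$. Suppose that $|\int(-1)^{y\cdot v}d\sigma(v)|>2^{-14}$ for at most $L$ vectors $y\in\F_2^s$. Then, for any complex function $\omega$ with $|\omega|\le1$, the set
\[
A=\Bigl\{g\in(\Z/4\Z)^s:\Bigl|\int\omega(v)\,i^{g\cdot v}d\sigma(v)\Bigr|\ge\frac14\Bigr\}
\]
has size $O(L^22^{(1-c_3)s})$.
\end{lemma}

\begin{proof}
Assume that $A$ is nonempty. Write $\widehat\sigma(g)=\int i^{g\cdot v}d\sigma(v)$ and $\Gamma=\{g:|\widehat\sigma(g)|\ge2^{-6}\}$. Suppose that $|\omega'|\le1$ and that $|\int\omega'(v)i^{g\cdot v}d\sigma|\ge\eta$ for every $g$ in a set $E$. Summing with suitable phases and applying the Cauchy--Schwarz inequality gives
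\begin{equation}\label{eq:cs}
\eta^2|E|^2\le2\sum_{g,g'\in E}|\widehat\sigma(g-g')|.
\end{equation}
If $E$ lies in one class modulo $2$, the hypothesis bounds the right side by $4L|E|+2^{-13}|E|^2$. Hence each class modulo $2$ contains at most $2^{15}L$ elements of $A$, and at most $2^{15}L$ elements of $\Gamma$. In particular $|\Gamma|\le2^{15}L2^s$.

Next apply \eqref{eq:cs} with $E=A$ and $\eta=1/4$. Since $|\widehat\sigma|\le2$, at least $|A|^2/128$ pairs in $A^2$ have their difference in $\Gamma$. So $A$ contains at least $|A|^4/(2^{14}|\Gamma|)$ solutions of $g_1-g_2=g_3-g_4$, and \eqref{eq:bsg} holds with $\kappa=2^{29}L2^s/|A|$.

Choose one element of $A'$ in each class modulo $2$ that $A'$ meets. As $g$ and $g'$ range over these representatives, the sums $g+2g'$ are distinct elements of $A'+A'+A'$. Therefore
\[
\Bigl(\frac{|A|}{(2\kappa)^{C_0}2^{15}L}\Bigr)^2\le(2\kappa)^{C_0}|A|.
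\]
Substituting for $\kappa$ gives $|A|^{1+3C_0}=O(L^{2+3C_0}2^{3C_0s})$. Take $c_3=1/(1+3C_0)$.
\end{proof}

\subsection{The first irregular digit}
Fix $\varepsilon=\min\{2^{-14},c_3/13\}$. Let $\nu$ be a probability measure on $\Z^s$ and let $J\ge1$. For $a\in(\Z/2^J\Z)^s$, $y\in\F_2^s$ and $0\le j\le J$, define
\[
W_j(a,y)=2^j\,\E_{v\sim\nu}\bigl[(-1)^{y\cdot v}\ind{2^j\mid a\cdot v}\bigr],\qquad W_j(a)=W_j(a,0).
\]
We say that $\nu$ is \emph{$J$-equidistributed} if, for uniform $a$ and for every $y$ and $j$,
\begin{equation}\label{eq:equi}
\P_a\bigl(|W_j(a,y)-\ind{y=0}|>\varepsilon\bigr)\le2^{-(1-\varepsilon)s}.
\end{equation}
As $W_0$ does not depend on $a$, the case $j=0$ means that $|W_0(a,y)|\le\varepsilon$ for all $y\ne0$.

\begin{proposition}\label{prop:lift}
Let $\nu$ be $J$-equidistributed, let $m\le s$, and let $v_1,\dots,v_m$ be independent with law $\nu$. The probability that some nonzero $a\in\Z^s$ satisfies
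\[
a\cdot v_1=\dots=a\cdot v_m=0\qquad\text{and}\qquad\nu(a^\perp)>2^{1-J}
\]
is $O(J\,2^{J(s-m)-\varepsilon s})$.
\end{proposition}

\begin{proof}
Call $a$ \emph{$j$-regular} if $W_j(a)\le1+\varepsilon$ and at most $2^{5\varepsilon s}$ vectors $y$ have $|W_j(a,y)|>\varepsilon$. This depends only on $a$ modulo $2^j$, and every $a$ is $0$-regular. Let $\mathcal A_j$ be the set of vectors $a\not\equiv0\pmod2$ for which $j$ is the first index at which regularity fails.

A vector as in the statement can be taken primitive. It has $W_J(a)>2$, so it belongs to some $\mathcal A_j$ with $1\le j\le J$. A union bound over residues modulo $2^j$ bounds the required probability by
\[
\sum_{j=1}^J2^{j(s-m)}\,\E_a\bigl[\mathbf 1_{\mathcal A_j}(a)W_j(a)^m\bigr].
\]
We show that each expectation is $O(2^{-\varepsilon s})$, using $1+\varepsilon\le2^{2\varepsilon}$.

\smallskip\noindent\emph{Case I: $W_j(a)\le1+\varepsilon$.}
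Then more than $2^{5\varepsilon s}$ vectors $y$ have $|W_j(a,y)|>\varepsilon$. By \eqref{eq:equi}, the expected number of such vectors is at most $1+2^{\varepsilon s}$. By Markov's inequality, this case contributes at most $2\cdot2^{-4\varepsilon s}2^{2\varepsilon s}$.

\smallskip\noindent\emph{Case II: $1+\varepsilon<W_j(a)\le7/4$.}
By \eqref{eq:equi}, the contribution is at most $2^{-(1-\varepsilon)s}(7/4)^s\le2^{-\varepsilon s}$.

\smallskip\noindent\emph{Case III: $W_j(a)>7/4$.}
Here $j\ge2$, because $W_1(a)=1+W_0(a,a\bmod2)\le1+\varepsilon$. Regularity at $j-1$ gives
\[
W_j(a)\le2W_{j-1}(a)\le2+2\varepsilon,\qquad W_j(a)-W_{j-1}(a)\ge1/2.
\]
Condition on $a$ modulo $2^{j-2}$, and let $a_0\in\Z^s$ represent this residue. We may assume that it is $(j-2)$-regular. Then $a\equiv a_0+2^{j-2}g\pmod{2^j}$ with $g$ uniform in $(\Z/4\Z)^s$.

Let $\sigma$ be the restriction of $2^{j-2}\nu$ to $\{v:2^{j-2}\mid a_0\cdot v\}$, and put $\omega(v)=i^{a_0\cdot v/2^{j-2}}$ on this set. By regularity, $\sigma$ satisfies the hypotheses of Lemma \ref{lem:four} with $L=2^{5\varepsilon s}$. The identity $4\cdot\ind{4\mid x}-2\cdot\ind{2\mid x}=i^x+i^{-x}$ gives
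\[
W_j(a)-W_{j-1}(a)=2\operatorname{Re}\int\omega(v)\,i^{g\cdot v}d\sigma(v).
\]
Hence $g$ lies in the set $A$ of that lemma. This case contributes
\[
O\bigl(4^{-s}\,2^{10\varepsilon s}\,2^{(1-c_3)s}(2+2\varepsilon)^s\bigr)=O(2^{(12\varepsilon-c_3)s})=O(2^{-\varepsilon s}).\qedhere
\]
\end{proof}

\section{The last exposure}\label{sec:last}

Fix $k\ge1$. In this section constants may depend on $k$. Put
\[
s=\lceil16(k+1)/\varepsilon\rceil\,r,\qquad J=r-\lceil\log s\rceil-h_0,
\]
where $h_0=h_0(k)\ge4$ is a large integer chosen below. Then $2^{-J}=O(r/N)$.

\subsection{Equidistribution in the quotient}
Let $B$ be a uniform $(D-s)$-subset of $Q$, and put $s'=s+\nul B$. Choose a maximal $B_0\subset B$ with $\nul B_0=0$. It has $D-s'$ points, and $\Phi(B_0)$ is also independent over $\R$. The lattice
\[
\mathcal L=\{f\in\Z^D:f\cdot\Phi(z)=0\text{ for all }z\in B_0\}
\]
has rank $s'$ and satisfies $\mathcal L\cap2\Z^D=2\mathcal L$. A basis $f_1,\dots,f_{s'}$ of $\mathcal L$ therefore reduces modulo $2$ to the coefficient vectors of a basis of $\cW(B)$. Define
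\[
F(z)=(f_1\cdot\Phi(z),\dots,f_{s'}\cdot\Phi(z))\in\Z^{s'}.
\]
Over $\R$, the vector $F(z)$ represents $\Phi(z)$ modulo the span of $\Phi(B_0)$. Over $\F_2$, it represents $\Phi(z)$ modulo the span of $\Phi(B)$. Let $\nu_B$ be the law of $F(z)$ for uniform $z\in Q\setminus B$.

\begin{proposition}\label{prop:equi}
With probability $1-O(N^{-k})$, we have $\nul B<k$ and the measure $\nu_B$ on $\Z^{s'}$ is $J$-equidistributed.
\end{proposition}

\begin{proof}
By \eqref{eq:nulltail} and Proposition \ref{prop:kernel}, outside an event of probability $O(N^{-k})$ we have $\nul B<k$ and
\begin{equation}\label{eq:levelzero}
|W_0(a,y)-\ind{y=0}|\le2(N^{-1/3}+D/N)\le\varepsilon/2\qquad\text{for all }y.
\end{equation}
It remains to control the increments $\Delta_j(a,y)=W_j(a,y)-W_{j-1}(a,y)$. For $1\le j\le J$ put
\[
h=h(j)=h_0+J-j\le r,\qquad q=q(j)=2\lceil s/\sqrt h\rceil\le4s/\sqrt h.
\]
Note that $2^j\le2^{-h}N/s$. Choose $h_0$ so large that $\sum_{h\ge h_0}h^{-2}\le\varepsilon/2$ and, for every $j$,
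\[
q\le\lfloor\gamma r\rfloor,\qquad(2h^2)^q\le2^{\varepsilon s/8}.
\]

We have the Fourier expansion
\[
\Delta_j(a,y)=\E_{v\sim\nu_B}(-1)^{y\cdot v}\sum_{\lambda\bmod2^j,\ \lambda\text{ odd}}\exp(2\pi i\lambda\,a\cdot v/2^j).
\]
Take the $q$th power and average over $a$. Only the odd coefficient tuples with $\sum_{l=1}^q\lambda_lv_l\equiv0\pmod{2^j}$ survive. Such a tuple can exist only if $\sum_lv_l\equiv0\pmod2$. It is determined by its entries outside a maximal subfamily of the $v_l$ that is independent modulo $2$. Consequently, for every $y$,
\begin{equation}\label{eq:moment}
\E_a\Delta_j(a,y)^q\le\mathcal M_j(B):=\E\Bigl[2^{j(q-\rank_{\F_2}(v_1,\dots,v_q))}\ind{\sum_lv_l\equiv0\ (\mathrm{mod}\ 2)}\Bigr],
\end{equation}
where $v_l=F(z_l)$ and $z_1,\dots,z_q$ are independent and uniform on $Q\setminus B$.

We now average over $B$ as well. Let $t=q-|\{z_1,\dots,z_q\}|$. A given value of $t$ has probability at most $2^q(2q/N)^t\le2^q(s/N)^t$. Conditioned on $t$, the set $S=B\cup\{z_1,\dots,z_q\}$ is uniform of a given size at most $D-(s-q)$. Moreover,
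\[
q-\rank_{\F_2}(v_1,\dots,v_q)\le\min\{q,\ t+\nul S\}\le t+\nul^*S.
\]
It follows that
\[
\E_B\mathcal M_j(B)\le2^q\sum_t2^{-ht}\,\E\Bigl[N^{\nul^*S}\ind{\sum_lv_l\equiv0\ (\mathrm{mod}\ 2)}\Bigm|t\Bigr].
\]
The terms with $t\ge q/4$ sum to $O(2^{-hq/4})=O(2^{-s})$, by \eqref{eq:nulltail}. If $t<q/4$, at least $q/2\ge\sqrt r$ of the points $z_l$ occur exactly once. When $\sum_lv_l\equiv0\pmod2$, these points all lie in a relation in $S$, so $|\cyc S|\ge\sqrt r$. Proposition \ref{prop:nearsquare} then bounds the conditional expectation by
\[
r^3N^{-(\log r)/8}+O(N2^{q-s})=O(N^22^{-s}).
\]
Altogether $\E_B\mathcal M_j(B)=O(N^22^{q-s})$. By the choice of $s$ and $h_0$, this gives $h^{2q}\,\E_B\mathcal M_j(B)\le2^{-s+\varepsilon s/4}$.

By Markov's inequality, outside an event of probability $r2^{-\varepsilon s/4}\le N^{-k}$,
\[
\sum_{j=1}^Jh(j)^{2q(j)}\mathcal M_j(B)\le2^{-s+\varepsilon s/2}.
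\]
Fix $B$ outside all the exceptional events, and fix $y$. Since each $q$ is even, \eqref{eq:moment} shows that $|\Delta_j(a,y)|\le h(j)^{-2}$ for all $j$, except for a proportion at most $2^{-s+\varepsilon s/2}\le2^{-(1-\varepsilon)s'}$ of the vectors $a$. Summing the increments and using \eqref{eq:levelzero} proves \eqref{eq:equi} in dimension $s'$.
\end{proof}

\subsection{Completing the proof of Theorem \ref{thm:distinct}}

\begin{proof}[Proof of Theorem \ref{thm:distinct}]
Only the first assertion remains. Adding points cannot decrease the rank defect, so assume that $m=D$. Let $z_1,\dots,z_D$ be a uniform sequence of distinct points, let $S$ be its underlying set, and let $B$ consist of its first $D-s$ points.

For $0\le u\le k$, let $\mathcal E_u$ be the event that $\nul B\ge u$ and that each of the last $k-u$ vectors $\Phi(z_l)$ lies in the real span of the first $D-k+u$.

\smallskip\noindent\emph{Step I: $\P(\mathcal E_u)=O((r/N)^k)$.}
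By \eqref{eq:nulltail}, $\P(\nul B\ge u)\le N^{-u}$. This settles $u=k$. For $u<k$, condition on a set $B$ with $\nul B\ge u$ that satisfies the conclusion of Proposition \ref{prop:equi}. At the cost of a factor $2$, treat the last $s$ points as independent and uniform on $Q\setminus B$.

Let $U\subset\R^{s'}$ be the span of the $F(z_l)$ with $l\le D-k+u$. Since $F$ vanishes on $B_0$,
\[
\dim U\le\nul B+s-(k-u)<s'.
\]
So $U$ is orthogonal to a nonzero integer vector. It also contains the first $s-k$ samples from $\nu_B$. By Proposition \ref{prop:lift}, $\nu_B(U)\le2^{1-J}$ except with probability
\[
O(J\,2^{2kJ-\varepsilon s})=O(N^{-k}).
\]
The last $k-u$ samples are independent of $U$. When $\nu_B(U)\le2^{1-J}$, their images all lie in $U$ with probability $O((r/N)^{k-u})$. Hence
\[
\P(\mathcal E_u)=O(N^{-k})+N^{-u}\,O((r/N)^{k-u})=O((r/N)^k).
\]

\smallskip\noindent\emph{Step II: Using the random order.}
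Fix a gapped $S$ such that $\Phi(S)$ has real rank at most $D-k$. We show that, over the random ordering of $S$, some $\mathcal E_u$ occurs with probability $\Omega(1)$.

The integer dependencies of $\Phi(S)$ form a lattice of rank at least $k$. As with $\mathcal L$, a basis of this lattice stays independent modulo $2$. Its reduction is thus a space $\mathcal R$ of relations with $\dim\mathcal R\ge k$. Let $T$ be the union of the short relations in $S$, and put $u=\min\{k,\nul T\}$. Then $\mathcal R$ contains a subspace $\mathcal R'$ of dimension $k-u$ whose nonzero members are all long.

Reveal the last $k-u$ points one at a time. Before each step, choose a nonzero member of $\mathcal R'$ that avoids the points already revealed. The next point lies in this member, and outside $T$, with probability at least $\theta/2$. So with probability at least $(\theta/2)^k$, the last $k-u$ points avoid $T$ and restriction to them is an isomorphism from $\mathcal R'$ to $\F_2^{k-u}$.

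In that case, integer dependencies lifting a basis of $\mathcal R'$ have a minor of odd determinant on these $k-u$ coordinates. Solving the corresponding real system expresses each of the last $k-u$ vectors through the first $D-k+u$. Given the revealed points, $T\subset B$ with probability at least $(1-2s/D)^r=\Omega(1)$, since $D\ge r^2/2$. Then $\nul B\ge u$, and $\mathcal E_u$ occurs.

Combining both steps with Lemma \ref{lem:medium}, we conclude that
\[
\P(\rank_\R\Phi(S)\le D-k)\le2^{-c_2r^2}+O(1)\sum_{u=0}^k\P(\mathcal E_u)=O((r/N)^k).\qedhere
\]
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{The transition in the degree}

\begin{corollary}\label{cor:degree}
Let $n\to\infty$, let $d=d(n)\ge2$ be arbitrary, and write $D=D(n,d)$.
\begin{itemize}
\item[(i)] We have $p_{n,d}(D)\to0$ if and only if $D=o(2^{n/2})$. In that case, for each fixed $k\ge1$,
\[
\P(\delta_{n,d}(D)\ge k)=(1+o(1))\frac{(D^22^{-n})^k}{k!}.
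\]
\item[(ii)] We have $p_{n,d}(D)=2^{-n+o(n)}$ if and only if $d=o(n)$.
\item[(iii)] If $m\le D$ and $m^22^{-n}\to\lambda\in(0,\infty)$, then $\delta_{n,d}(m)$ converges in distribution to a Poisson variable of mean $\lambda$.
\end{itemize}
\end{corollary}

\begin{proof}
With $R_m$ in place of $\delta_{n,d}(m)$, parts (i) and (iii) are the classical asymptotics for the birthday problem with $2^{n-1}$ days. Theorem \ref{thm:main} transfers them. It also gives $p_{n,d}(D)=\Theta(\min\{1,D^22^{-n}\})$. Part (ii) follows because $D=2^{o(n)}$ exactly when $d=o(n)$.
\end{proof}

For $d\le n/2$ we have $D=2^{(H(d/n)+o(1))n}$. The transition in (i) is therefore at $d/n=H^{-1}(1/2)=0.1100\ldots$.

\subsection{Simplicial faces and sign components}
Take $n$ independent uniform sign vectors of length $m\ge D(n,2)$, and arrange them as the columns of a matrix. Suppose that the tensor squares of its first $D(n,2)$ rows are independent. As explained in \cite[Sections 10 and 11]{Luh}, the columns then generate a simplicial face of the set of $m\times m$ correlation matrices. They can also be recovered, up to order and signs, from any positive mixture of their rank-one matrices. By Corollary \ref{cor:degree}, both conclusions fail with probability at most $(\frac14+o(1))n^42^{-n}$.

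\begin{thebibliography}{99}

\bibitem{ASW}
E.~Abbe, A.~Shpilka, and A.~Wigderson.
Reed--Muller codes for random erasures and errors.
\emph{IEEE Trans. Inform. Theory}, 61(10):5229--5252, 2015.

\bibitem{Ari}
E.~Ar\i kan.
Channel polarization: a method for constructing capacity-achieving codes for symmetric binary-input memoryless channels.
\emph{IEEE Trans. Inform. Theory}, 55(7):3051--3073, 2009.

\bibitem{BV}
P.~Baldi and R.~Vershynin.
Boolean polynomial threshold functions and random tensors.
arXiv:1803.10868v1, 2018.

\bibitem{BHL}
I.~Ben-Eliezer, R.~Hod, and S.~Lovett.
Random low-degree polynomials are hard to approximate.
\emph{Comput. Complexity}, 21(1):63--81, 2012.

\bibitem{BHSS}
S.~Bhandari, P.~Harsha, R.~Saptharishi, and S.~Srinivasan.
Vanishing spaces of random sets and applications to Reed--Muller codes.
In \emph{37th Computational Complexity Conference}, 2022.

\bibitem{FJLS}
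A.~Ferber, V.~Jain, K.~Luh, and W.~Samotij.
On the counting problem in inverse Littlewood--Offord theory.
\emph{J. Lond. Math. Soc. (2)}, 103(4):1333--1362, 2021.

\bibitem{Gre}
A.~Grebennikov.
Optimal bound for the polynomial Littlewood--Offord problem.
arXiv:2610.08708, 2026.

\bibitem{HSW}
X.~Hu, Z.~Song, and X.~Wu.
Sharp singularity asymptotics for discrete random matrices.
arXiv:2609.39463, 2026.

\bibitem{KLP}
T.~Kaufman, S.~Lovett, and E.~Porat.
Weight distribution and list-decoding size of Reed--Muller codes.
\emph{IEEE Trans. Inform. Theory}, 58(5):2689--2696, 2012.

\bibitem{Luh}
K.~Luh.
Linear independence of random Boolean tensor powers at the dimension threshold.
arXiv:2609.23858, 2026.

\bibitem{MS}
F.~J. MacWilliams and N.~J.~A. Sloane.
\emph{The Theory of Error-Correcting Codes}.
North-Holland, 1977.

\bibitem{RS}
A.~Rao and O.~Sprumont.
A criterion for decoding on the BSC.
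arXiv:2202.00240, 2022.

\bibitem{SS}
O.~Sberlo and A.~Shpilka.
On the performance of Reed--Muller codes with respect to random errors and erasures.
arXiv:1811.12447, 2018.

\bibitem{Reg}
\emph{Singularity of random regular graphs}.
Preprint, arXiv:2612.20674, 2026.

\bibitem{TV}
T.~Tao and V.~Vu.
\emph{Additive Combinatorics}.
Cambridge University Press, 2006.

\bibitem{Tik}
K.~Tikhomirov.
Singularity of random Bernoulli matrices.
\emph{Ann. of Math. (2)}, 191(2):593--634, 2020.

\bibitem{Wei}
V.~K. Wei.
Generalized Hamming weights for linear codes.
\emph{IEEE Trans. Inform. Theory}, 37(5):1412--1418, 1991.

\bibitem{Xie}
X.~Xie.
Boolean threshold functions, neuron capacity, and memory retrieval.
arXiv:2609.29756, 2026.

\end{thebibliography}

\end{document}
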